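# The Annealing Adversary: Monotone Circuits for Majority Have Superlinear Size

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every monotone circuit for the majority of $n$ bits has $\Omega(n\log\log n)$ gates. This answers, in the negative, the long-standing question of whether majority has monotone circuits of linear size. More generally, testing whether at least $k$ of $n$ bits are ones requires $\Omega(n\log\log k)$ monotone gates for $4\le k\le n/2$, which determines exactly which threshold functions have linear monotone complexity. The bound extends to approximate majority and to circuits with a few negations. The proof applies an annealing schedule, resembling that of Goodrich's Annealing sort, to construct an input that a small circuit miscounts.

## 1 Introduction

A ***monotone circuit*** is a Boolean circuit made of two-input AND and OR gates, with unrestricted fan-out. Its ***size*** is its number of gates. The ***threshold function*** $\mathrm{Th}^n_k$ is 1 when at least $k$ of its $n$ inputs are 1, and ***majority*** is the case $k=\lceil n/2\rceil$.

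If negations are allowed, majority has circuits of size $O(n)$, since the inputs can be added in binary [16]. Without negations, the best known size is $O(n\log n)$, first obtained from the sorting network of Ajtai, Komlós, and Szemerédi [1].¹ Monotone lower bounds for majority have been studied since the 1970s (e.g., see [5, 22]), but to our knowledge all previous ones are linear. In this paper, we show that linear size is impossible.

The question also has a meaning for data-oblivious algorithms. By the zero-one principle [13], a monotone circuit for majority is the same thing as a fixed sequence of min and max operations that finds a median. Such a program is more general than a comparator network, because it may copy a value and use it many times. Thus, we are asking whether copying allows compare-exchange operations to find a median obliviously in linear time.

---
¹ All logarithms are to base 2.

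### 1.1 Previous Related Work

**Monotone Circuits for Thresholds.** Bloniarz [4] proved a lower bound of about $3n$ for majority, and Dunne [7] improved it to about $3.5n$. A bound of about $4n$ is attributed to unpublished work of Long (see [5]). For fixed $k$, Sergeev [20] gives circuits of size $2n\log k+o(n)$ and shows that $\mathrm{Th}^n_3$ has complexity asymptotic to $3n$. Hoory, Magen, and Pitassi [10] construct small monotone circuits for exact and approximate majority. Dobrokhotova-Maikova *et al.* [6] review the related work on depth. Razborov's approximation method [19] gives much larger bounds for other functions, but we know of no superlinear bound for a threshold function obtained from it.

**Selection Networks.** Alekseyev [2] showed that a comparator network for the median needs $\Omega(n\log n)$ comparators. Pippenger [17] and Jimbo and Maruoka [11] give networks of this order with small constants. Alekseyev labels each wire with the least number of input ones that can put a one on it, and Kahale *et al.* [12] develop related arguments for sorting. We use a variant of this label. Alekseyev's counting, however, relies on each comparator having exactly two inputs and two outputs, and it does not survive copying.

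**Sorting and Merging.** Monotone circuits that output a whole sorted sequence need $\Omega(n\log n)$ gates, as shown by Lamagna and Savage [14] for sorting and by Pippenger and Valiant [18] for merging. From this line of work we take the observation that a gate switches at most once along an increasing chain of inputs. Those proofs depend on having many outputs, whereas majority has only one.

**Annealing Sort.** Goodrich [9], building on randomized Shellsort [8], sorts by rounds of random local moves governed by a falling temperature. His analysis passes to zero-one inputs, classifies regions by their position relative to a crossover point, and tracks their dirtiness from one temperature to the next. We borrow this terminology, although none of his lemmas, for an adversary that also has a falling temperature.

### 1.2 Our Results

Let $m=\min\{k,n-k+1\}$. We show that, for $m\ge4$, every monotone circuit for $\mathrm{Th}^n_k$ has size $\Omega(n\log\log m)$. Dynamic programming gives circuits of size $O(nm)$. Hence, a sequence of threshold functions has linear-size monotone circuits if and only if $m$ is bounded.

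For majority, the bound is $\Omega(n\log\log n)$, and it holds even if $\frac12\log\log n$ NOT gates are allowed. We also show that separating inputs of density at most $1/2-\epsilon$ from those of density at least $1/2+\epsilon$ takes $\Omega(n\log\log(1/\epsilon))$ monotone gates. We do not determine the exact order of growth for majority, which remains between $n\log\log n$ and $n\log n$.

Our adversary grows a set of input ones, and its temperature is the number of ones still missing from the threshold. In each round, it picks variables at random and tries to mask them, that is, to switch on a few other variables so that the chosen ones have only a local effect. If enough masks hold, the adversary crosses the threshold without the circuit noticing. Otherwise, a measure of dirtiness drops, and in a small circuit this cannot happen in every round.

## 2 Masking Variables

Write $[\tau]=\{1,\ldots,\tau\}$, with $[0]=\emptyset$. We identify an input with the set $X\subseteq[n]$ of positions of its ones.

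A ***network*** is a directed acyclic graph with the following properties:

- It has $n$ input nodes, $x_1,\ldots,x_n$, which have no predecessors.
- Every other node has at most two predecessors and computes a monotone Boolean function of them. Constants and copies are allowed.
- Every node has at most two successors.

We write $g(X)$ for the value of node $g$ on input $X$. This value is monotone in $X$.

Until Section 3.3, we fix a network with $N$ nodes, including the inputs, of which at most $n/100$ are ***marked***. (For a monotone circuit, only the output will be marked.) Put
$$r=\lceil 2N/n\rceil\ge2 .$$
A node is ***near*** $x_i$ if it can be reached from $x_i$ by a directed path with at most $r$ edges. Fewer than $2^{r+1}$ nodes are near any one input.

### 2.1 Crossover Points and Regions

Let $B\subseteq[n]$ be a ***base*** set and let $W\ge1$ be an integer ***budget***. Define the ***crossover point*** of a node $g$ by
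$$c_{B,W}(g)=\min\bigl\{\tau\in\{0,\ldots,n\} : g(B\cup A)=1\text{ for some }A\subseteq[\tau]\text{ with }|A|\le W\bigr\},$$
where the minimum of the empty set is $\infty$. For example, if $B=\emptyset$ and $W=n$, this is the step at which $g$ switches when the variables are turned on in order. By monotonicity,
$$B\subseteq B'\ \text{ and }\ W\le W'\quad\Longrightarrow\quad c_{B',W'}(g)\le c_{B,W}(g).\tag{1}$$

For the rest of this section, fix $B$ and $W$, with $|B|\le n/100$. For $i\notin B$, we have $c_{B,W}(x_i)=i$, and we make the following definitions.

- The ***region*** $R_i$ is the set of nodes reachable from $x_i$ by a directed path on which every node has crossover point $i$. It includes $x_i$ and no other input node.
- The ***boundary*** $\partial_i$ is the set of nodes outside $R_i$ that have a predecessor in $R_i$.
- The ***closure*** of the region is $\overline R_i=R_i\cup\partial_i$.

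No node of $\partial_i$ has crossover point $i$, for otherwise it would belong to $R_i$. We call a node of $\partial_i$ ***early*** if its crossover point is less than $i$, and ***late*** if it is greater than $i$.

Finally, an index $i$ is ***tame*** if $i\notin B$, $|R_i|\le r$, and $R_i$ contains no marked node.

**Lemma 2.1:** *At least $2n/5$ indices are tame. If $i$ is tame, then $|\partial_i|\le2r$, every node of $\partial_i$ is near $x_i$, and $\overline R_i$ intersects $\overline R_j$ for at most $9r$ indices $j$, including $j=i$.*

**Proof:** The regions are pairwise disjoint, since a node has only one crossover point. So at most $N/r\le n/2$ of them have more than $r$ nodes, and at most $n/100$ contain a marked node. Since $|B|\le n/100$, at least $0.48n$ indices are tame.

Let $i$ be tame. Each node has at most two successors, so $|\partial_i|\le2r$ and $|\overline R_i|\le3r$. Every node of $R_i$ is reached from $x_i$ by a path inside $R_i$, which has at most $r-1$ edges. Hence, the boundary is near $x_i$. Lastly, a node lies in $\overline R_j$ only if it or one of its predecessors lies in $R_j$. So each node lies in at most three closures, which gives the bound $9r$. ∎

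### 2.2 Masks

Let $i$ be tame. For each early node $g\in\partial_i$, fix a set $A_g\subseteq[i-1]$ with $|A_g|\le W$ and $g(B\cup A_g)=1$. The ***mask*** $S_i$ is the union of these sets. Thus,
$$S_i\subseteq[i-1]\qquad\text{and}\qquad|S_i\cup\{i\}|\le2rW+1\le3rW.\tag{2}$$

The mask turns on the early boundary nodes, and we would like the late ones to stay off, even after the base has grown. We say that a set $B^*\supseteq B$ ***spoils*** $i$ if some late node $g\in\partial_i$ has
$$c_{B^*,\,3rW}(g)\le i .$$
Here the region, its boundary, and the word "late" still refer to $(B,W)$.

**Lemma 2.2 (Masking Lemma):** *Suppose that $i$ is tame and that $B^*\supseteq B$ does not spoil $i$. If*
$$B\cup S_i\subseteq X\subseteq B^*\cup S_i,$$
*then every node outside $R_i$ has the same value on $X$ as on $X\cup\{i\}$.*

**Proof:** An early node $g\in\partial_i$ is 1 on both inputs, since both contain $B\cup A_g$.

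A late node $g\in\partial_i$ has $c_{B^*,3rW}(g)>i$. By (2), $S_i\cup\{i\}$ is a subset of $[i]$ of size at most $3rW$. Hence, $g(B^*\cup S_i\cup\{i\})=0$, and so $g$ is 0 on both inputs.

The remaining nodes outside $R_i$ are handled by induction in topological order. Each is either an input node other than $x_i$, or a gate all of whose predecessors lie outside $R_i$. ∎

Several masked variables can be turned on together, provided their closures are disjoint.

**Lemma 2.3 (Superposition Lemma):** *Let $X\subseteq[n]$, and let $H$ be a set of tame indices with pairwise disjoint closures. Suppose that, for each $i\in H$, every node outside $R_i$ has the same value on $X$ as on $X\cup\{i\}$. Then every marked node has the same value on $X$ as on $X\cup H$.*

**Proof:** We show by induction in topological order that
$$g(X\cup H)=\begin{cases}g(X\cup\{i\})&\text{if }g\in R_i\text{ for some }i\in H,\\ g(X)&\text{otherwise.}\end{cases}$$
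This is clear for input nodes, so let $g$ be a gate.

Suppose that $g\in\overline R_i$ for some $i\in H$. No predecessor of $g$ lies in $R_j$ for another $j\in H$, since then $g$ would lie in $\overline R_j$. By induction and the hypothesis on $i$, each predecessor therefore has the same value on $X\cup H$ as on $X\cup\{i\}$. So $g(X\cup H)=g(X\cup\{i\})$, and this equals $g(X)$ if $g\notin R_i$.

If $g$ lies in none of these closures, then its predecessors lie in none of these regions, and $g(X\cup H)=g(X)$ by induction.

The lemma follows, since the region of a tame index contains no marked node. ∎

## 3 The Annealing Adversary

Fix an integer $k$ with $1\le k\le n/100$. A ***hiding pair*** is a pair of inputs $X\subseteq Y$, with $|Y|=k$, on which every marked node takes the same value. Its ***gap*** is $k-|X|$. If a marked node computes $\mathrm{Th}^n_k$, then there is no hiding pair with a positive gap.

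Suppose the adversary wants a gap of at least $T$, for an integer $T\ge1$. It uses $L=20\cdot2^r$ rounds, and its ***annealing schedule*** consists of two sequences:

- The ***budgets*** are $W_j=(3r)^j$, for $j=0,\ldots,L$.
- The ***temperatures*** are defined backward, by $T_L=T$ and $T_j=4W_{j+1}T_{j+1}$.

Putting $Q=(12r)^{L^2}$, we have
$$T_0=4^L(3r)^{L(L+1)/2}\,T\le QT.\tag{3}$$

Progress is measured by the ***dirtiness***
$$D(B,W)=\bigl|\{(i,g): i\in[n],\ g\text{ is near }x_i,\ c_{B,W}(g)>i\}\bigr| .$$
Since fewer than $2^{r+1}$ nodes are near each input,
$$0\le D(B,W)<2^{r+1}n=Ln/10.\tag{4}$$

The adversary is shown in Figure 1. It is used only in an existence proof, so its running time does not matter.

> Start with a base $B_0$ of size $k-T_0$.
> **for** $j=0$ to $L-1$ **do**
> &emsp;**if** some $B^*\supseteq B_j$ of size $k-T_{j+1}$ has $D(B^*,W_{j+1})\le D(B_j,W_j)-n/10$ **then**
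> &emsp;&emsp;Set $B_{j+1}=B^*$.
> &emsp;**else**
> &emsp;&emsp;Build a hiding pair from random masks, as in Lemma 3.2, and **stop**.

Figure 1: The annealing adversary.

### 3.1 Analysis of One Round

We first note that spoiling a mask uses up dirtiness.

**Lemma 3.1:** *The number of indices that are tame for $(B,W)$ and spoiled by $B^*\supseteq B$ is at most $D(B,W)-D(B^*,3rW)$.*

**Proof:** By (1), every pair counted in $D(B^*,3rW)$ is also counted in $D(B,W)$. Suppose that $B^*$ spoils $i$ at the late node $g$. By Lemma 2.1, $g$ is near $x_i$. So $(i,g)$ is counted in $D(B,W)$ but not in $D(B^*,3rW)$. Different indices give different pairs. ∎

**Lemma 3.2 (Cooling Lemma):** *Let $0\le j<L$ and $|B|=k-T_j$. Then at least one of the following holds.*

*(a) Some $B^*\supseteq B$ of size $k-T_{j+1}$ satisfies $D(B^*,W_{j+1})\le D(B,W_j)-n/10$.*

*(b) There is a hiding pair $(X,Y)$ with $X\supseteq B$ and gap $T_{j+1}$.*

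**Proof:** Write $h=T_{j+1}$, and take regions, tameness, and masks with respect to $(B,W_j)$. Assume that (a) fails. Since $W_{j+1}=3rW_j$, Lemma 3.1 shows that
$$\text{every }B^*\supseteq B\text{ of size }k-h\text{ spoils fewer than }n/10\text{ tame indices.}\tag{5}$$

For a set $Z$ with $|Z|\le k-h$, define $\operatorname{fill}(Z)=Z\cup[p]$, where $p\ge0$ is the least integer for which this union has size $k-h$. Enlarging $Z$ cannot increase $p$. Hence, if $Z\subseteq Z'$ and $|Z'|\le k-h$, then
$$\operatorname{fill}(Z')\subseteq\operatorname{fill}(Z)\cup Z'.\tag{6}$$

Draw $i_1,\ldots,i_{2h}$ independently and uniformly from the tame indices. By (2), the union of $B$ and their masks has size at most
$$k-T_j+2hW_{j+1}=k-2hW_{j+1}\le k-h .$$
So we may define
$$X=\operatorname{fill}\Bigl(B\cup\bigcup_{\ell}S_{i_\ell}\Bigr)\qquad\text{and}\qquad X_a=\operatorname{fill}\Bigl(B\cup\bigcup_{\ell\ne a}S_{i_\ell}\Bigr),\quad a=1,\ldots,2h .$$
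The set $X_a$ contains $B$, has size $k-h$, and does not depend on $i_a$. By (6),
$$B\cup S_{i_a}\subseteq X\subseteq X_a\cup S_{i_a}.\tag{7}$$

Say that draw $a$ ***fails*** if any of the following occurs:

1. $X_a$ spoils $i_a$.
2. $i_a\in X_a$.
3. $\overline R_{i_a}$ intersects $\overline R_{i_\ell}$ for some $\ell\ne a$.

Fix all draws other than $i_a$. By (5), fewer than $n/10$ values of $i_a$ cause the first event. At most $k$ values cause the second. By Lemma 2.1, the number that cause the third is at most
$$9r\cdot2h=\frac{18r\,T_j}{4W_{j+1}}\le\frac{3k}{2},$$
because $T_j\le k$ and $W_{j+1}\ge3r$. In total, at most $n/10+5k/2\le n/8$ values cause a failure, out of at least $2n/5$ tame indices. So each draw fails with probability at most $5/16<1/2$.

By linearity of expectation, there is an outcome in which at least $h$ draws do not fail. Fix such an outcome, and let $H$ consist of the indices chosen in exactly $h$ of these draws.

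Since the third event did not occur for them, these indices are distinct and their closures are pairwise disjoint. Since the second did not occur, and $i\notin S_i$, inclusion (7) shows that none of them lies in $X$. Thus, $Y=X\cup H$ has size $k$.

Since the first event did not occur, (7) allows us to apply the Masking Lemma (2.2) to each $i_a\in H$, with $B^*=X_a$. The Superposition Lemma (2.3) then shows that every marked node has the same value on $X$ as on $Y$. This proves (b). ∎

### 3.2 Analysis of the Schedule

The schedule has more rounds than the dirtiness can pay for.

**Lemma 3.3 (Hiding Lemma):** *Let $T\ge1$ be an integer and let $|B|\le k-QT$. Then there is a hiding pair $(X,Y)$ with $X\supseteq B$ and gap at least $T$.*

**Proof:** By (3), we can extend $B$ to a set $B_0$ of size $k-T_0$. Run the adversary of Figure 1. If it completed all $L$ rounds without stopping, then (4) would give
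$$D(B_L,W_L)\le D(B_0,W_0)-Ln/10<0,$$
which is impossible. So alternative (a) of Lemma 3.2 fails in some round $j$. Alternative (b) then provides a hiding pair with $X\supseteq B_j\supseteq B$ and gap $T_{j+1}\ge T$. ∎

The quantity $Q$ is only doubly exponential in $r$. Indeed, since $r\ge2$,
$$\log\log Q=2r+\log400+\log\log(12r)\le3r+9.\tag{8}$$

### 3.3 The Lower Bounds

For a monotone network computing $\mathrm{Th}^n_k$, Lemma 3.3 with $B=\emptyset$ and $T=1$ already gives $k<Q$, and hence $3r+9>\log\log k$. We prove a more general statement, handling negations by a lexicographic argument that goes back to Markov [15].

**Theorem 3.4:** *Let $\Delta$ and $k$ be positive integers with $2\Delta\le k\le n/100$. Suppose that a circuit of AND, OR, and NOT gates accepts every input with $k$ ones and rejects every input with at most $k-\Delta$ ones. If it has $s$ gates, of which $b$ are NOT gates, then*
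$$s\ \ge\ \frac n{18}\Bigl(\log\log\frac k\Delta-b\Bigr)-n .$$

**Proof:** We may assume that $b\le\log\log(k/\Delta)$, since otherwise there is nothing to prove. In particular, $b+1\le k\le n/100$.

The circuit has at most $2s$ wires. Wherever a node has $f>2$ outgoing wires, distribute its value through a binary tree of $f-2$ copy nodes. The resulting circuit has fan-out at most two and $N\le n+3s$ nodes, so
$$r=\lceil2N/n\rceil\le3+6s/n.\tag{9}$$
Mark the output node and the predecessor of each NOT gate.

List the NOT gates in topological order, and let $\sigma(X)\in\{0,1\}^b$ be the vector of values entering them on input $X$. If $X\subseteq X'$, then $\sigma(X)\le\sigma(X')$ in lexicographic order. To see this, consider the first coordinate where the two vectors differ. All earlier NOT gates have the same outputs on both inputs, and once those outputs are fixed, this coordinate is a monotone function of the input.

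Let $M=2^b$, and suppose for a contradiction that $k\ge Q^M\Delta$. We construct sets
$$\emptyset=Z_0\subseteq Z_1\subseteq\cdots\subseteq Z_M,\qquad|Z_u|\le k-Q^{M-u}\Delta,$$
along which $\sigma$ strictly increases. This is impossible, since $\sigma$ takes at most $M$ values.

Given $Z_u$ with $u<M$, replace each NOT gate by the constant that it outputs on $Z_u$. This frozen circuit is a network with $N$ nodes. Apply Lemma 3.3 to it, with $B=Z_u$ and $T=Q^{M-u-1}\Delta$. We obtain a hiding pair $(X,Y)$ for the frozen circuit, with $X\supseteq Z_u$ and $|X|\le k-T\le k-\Delta$.

Suppose that $\sigma(X)=\sigma(Z_u)$. Then the frozen and original circuits agree at every node on $X$. Because $(X,Y)$ is a hiding pair, the frozen circuit also has the values $\sigma(Z_u)$ at the predecessors of the NOT gates on $Y$. So each frozen constant is the negation of its predecessor on $Y$, and the two circuits agree at every node on $Y$ as well. The output is marked, so the original circuit gives the same answer on $X$ and $Y$. But it must reject $X$ and accept $Y$.

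Hence, $\sigma(X)>\sigma(Z_u)$, and we may take $Z_{u+1}=X$. This completes the construction and yields the contradiction.

It follows that $k/\Delta<Q^M$. By (8) and (9),
$$\log\log(k/\Delta)<b+3r+9\le b+18+18s/n,$$
which rearranges to the stated bound. ∎

The restriction $k\le n/100$ is removed by fixing some of the inputs, which gives our main result.

**Theorem 3.5:** *The following bounds hold, with absolute implied constants.*

*(a) If $m=\min\{k,n-k+1\}\ge4$, then every circuit for $\mathrm{Th}^n_k$ with at most $\frac12\log\log m$ NOT gates has size $\Omega(n\log\log m)$.*

*(b) Every circuit for majority with at most $\frac12\log\log n$ NOT gates has size $\Omega(n\log\log n)$. In particular, this holds for every monotone circuit.*

*(c) Let $1/n\le\epsilon\le1/4$. Every monotone circuit that rejects all inputs with at most $(1/2-\epsilon)n$ ones, and accepts all inputs with at least $(1/2+\epsilon)n$ ones, has size $\Omega(n\log\log(1/\epsilon))-O(n)$.*

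**Proof:** See Appendix A. ∎

We note two consequences. First, any fixed sequence of min and max operations that computes the median of $n$ numbers has length $\Omega(n\log\log n)$, even if copying is free, since on zero-one inputs it is a monotone circuit.

Second, recall that a ***slice function*** is 0 on all inputs below some weight and 1 on all inputs above that weight. Berkowitz [3] and Valiant [21] showed that a circuit of size $s$ for a slice function can be converted into a monotone circuit of size $O(s+n\log^2n)$. Majority is a slice function with $s=O(n)$. So the term $n\log^2n$ cannot be replaced by any function that is $o(n\log\log n)$.

## 4 Conclusion

We have shown that majority has no monotone circuits of linear size, and that a threshold function has such circuits only when its threshold is within a constant of $1$ or $n$. The proof lowers the distance to the threshold according to an annealing schedule, until it finds a temperature at which random masks survive.

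Several questions remain.

- Is the monotone complexity of majority $\Theta(n\log n)$? Our argument loses one exponential in (4), where the dirtiness counts every node near an input, although a tame region contains only $r$ of them.
- For fixed $k$ and large $n$, the monotone complexity of $\mathrm{Th}^n_k$ per variable lies between $\Omega(\log\log k)$ and $O(\log k)$. What is its order of growth?
- How many negations are needed to compute majority in linear size? Theorem 3.4 implies that at least $\log\log n-O(1)$ are necessary.

## References

[1] M. Ajtai, J. Komlós, and E. Szemerédi. Sorting in $c\log n$ parallel steps. *Combinatorica*, 3:1–19, 1983.

[2] V. E. Alekseyev. Sorting algorithms with minimum memory. *Kibernetika*, 5, 1969.

[3] S. J. Berkowitz. On some relationships between monotone and non-monotone circuit complexity. Technical report, University of Toronto, 1982.

[4] P. A. Bloniarz. *The Complexity of Monotone Boolean Functions and an Algorithm for Finding Shortest Paths in a Graph*. PhD thesis, MIT, 1979.

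[5] R. B. Boppana and M. Sipser. The complexity of finite functions. In *Handbook of Theoretical Computer Science*, volume A, 1990.

[6] N. Dobrokhotova-Maikova, A. Kozachinskiy, and V. Podolskii. Towards simpler sorting networks and monotone circuits for majority. arXiv:2310.12270, 2023.

[7] P. E. Dunne. Lower bounds on the monotone network complexity of threshold functions. In *22nd Allerton Conference*, 1984.

[8] M. T. Goodrich. Randomized Shellsort: A simple oblivious sorting algorithm. arXiv:0909.1037, 2009.

[9] M. T. Goodrich. Spin-the-bottle sort and Annealing sort: Oblivious sorting via round-robin random comparisons. arXiv preprint, 2010.

[10] S. Hoory, A. Magen, and T. Pitassi. Monotone circuits for the majority function. In *APPROX-RANDOM*, 2006.

[11] S. Jimbo and A. Maruoka. A method of constructing selection networks with $O(\log n)$ depth. *SIAM J. Comput.*, 25, 1996.

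[12] N. Kahale, T. Leighton, Y. Ma, C. G. Plaxton, T. Suel, and E. Szemerédi. Lower bounds for sorting networks. In *STOC*, 1995.

[13] D. E. Knuth. *The Art of Computer Programming*, volume 3, second edition. Addison-Wesley, 1998.

[14] E. A. Lamagna and J. E. Savage. Combinational complexity of some monotone functions. In *15th Symposium on Switching and Automata Theory*, 1974.

[15] A. A. Markov. On the inversion complexity of a system of functions. *J. ACM*, 5, 1958.

[16] D. E. Muller and F. P. Preparata. Bounds to complexities of networks for sorting and for switching. *J. ACM*, 22, 1975.

[17] N. Pippenger. Selection networks. *SIAM J. Comput.*, 20, 1991.

[18] N. Pippenger and L. G. Valiant. Shifting graphs and their applications. *J. ACM*, 23, 1976.

[19] A. A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. *Dokl. Akad. Nauk SSSR*, 281, 1985.

[20] I. S. Sergeev. On the complexity of monotone circuits for threshold symmetric Boolean functions. *Diskretnaya Matematika*, 32, 2020.

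[21] L. G. Valiant. Negation is powerless for Boolean slice functions. *SIAM J. Comput.*, 15, 1986.

[22] I. Wegener. *The Complexity of Boolean Functions*. Wiley-Teubner, 1987.

## A Proving the Bounds for All Thresholds

In this appendix, we derive Theorem 3.5 from Theorem 3.4. We use the standard fact that fixing inputs and eliminating the resulting constants increases neither the size of a circuit nor its number of NOT gates.

**Exact Thresholds.** Exchanging AND and OR gates turns a circuit for $\mathrm{Th}^n_k$ into one for $\mathrm{Th}^n_{n-k+1}$. So we may assume that $k=m\le(n+1)/2$. The function depends on all its variables, so every circuit for it has $s\ge n-1$ gates. This proves (a) when $m$ is below any fixed constant, and we may assume that $m\ge200$.

Let $k'=\lfloor m/100\rfloor\ge2$, and fix $m-k'$ inputs to 1. The remaining circuit computes $\mathrm{Th}^{n'}_{k'}$, where
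$$n'=n-m+k'\ge\max\{n/2,\ m\}\ge100k' .$$
Theorem 3.4, with $\Delta=1$, gives
$$s\ge\frac{n'}{18}\bigl(\log\log k'-b-18\bigr).$$
Since $\log\log k'=\log\log m-O(1)$, this proves (a). For majority, $\log\log m=\log\log n-O(1)$, so the same inequality proves (b).

**Approximate Majority.** The claim in (c) is trivial when $\epsilon$ is above any fixed positive constant. So assume that $\epsilon$ is sufficiently small, which also makes $n\ge1/\epsilon$ large. Put
$$k=\lceil(1/2+\epsilon)n\rceil,\qquad\Delta=k-\lfloor(1/2-\epsilon)n\rfloor\le4\epsilon n,\qquad k'=\lfloor n/400\rfloor .$$
Fix $k-k'$ inputs to 1. The remaining circuit has $n'\ge n/4\ge100k'$ inputs. It accepts every input with $k'$ ones and rejects every input with at most $k'-\Delta$ ones. Moreover, $k'/\Delta\ge1/(3200\epsilon)\ge2$. Theorem 3.4, with $b=0$, now gives (c). ∎
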